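\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Critical temperature of the $\Phi^4_3$ model]{Dimensional reduction and the critical temperature of the $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the renormalized $\phi^4$ quantum field in $2+1$ dimensions at temperature $T$, that is, the $\Phi^4_3$ measure on a periodic slab of thickness $1/T$.
For large $T$, we show that its rescaled magnetization lies between the magnetizations of two $\Phi^4_2$ models whose mass parameters differ by $O(T^{-1}\log^{16}T)$.
The estimate is uniform in the volume and holds across the phase transition.
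It follows that the critical mass parameter is $\frac{3}{4\pi}T\log T+\mu_*T+O(\log^{16}T)$, where $\mu_*$ is the critical parameter of $\Phi^4_2$.
This proves the formula for the critical temperature predicted by Einhorn and Jones and identifies its nonperturbative constant.
We also obtain rates of convergence for the critical points of the lattice approximations of $\Phi^4_2$ and $\Phi^4_3$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

\subsection{Motivation}
This paper concerns the $\phi^4$ quantum field in two space dimensions at high temperature.
We have two goals: to compare it with a classical field in the plane, with an error that does not depend on the volume, and to locate its phase transition.

Kirzhnits and Linde \cite{KL}, Weinberg \cite{Wei}, and Dolan and Jackiw \cite{DJ} argued that a broken symmetry of a quantum field is in general restored by heating.
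Perturbation theory is infrared divergent at the transition, and the standard remedy is dimensional reduction \cite{Gin,AP,FKRS,Sac}.
The Euclidean field at temperature $T$ lives on a slab of thickness $1/T$.
One replaces it by a field in one dimension less, matches the parameters perturbatively, and reads off the critical temperature from the critical point of the reduced model.
The last step interchanges the thin-slab limit with the infinite-volume limit at a point where the correlation length is expected to diverge.
Convergence in each fixed volume does not justify it.

The $\Phi^4_3$ model is the basic relativistic theory that has been constructed and in which this question arises.
Einhorn and Jones \cite{EJ} predicted that its critical temperature is determined by
\begin{align}\label{E:EJ}
 \mu\approx\frac{3}{4\pi}T\log\frac{2\pi kT}{3},
\end{align}
where $-\mu$ is the renormalized squared mass and $k$ is a constant that perturbation theory cannot compute.
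This is \cite[Eq.~(1)]{BITU} written in our normalization.
The formula was studied by simulation in \cite{BITU}, where it is also pointed out that the rigorous lattice bounds on the critical temperature do not survive the continuum limit.
We know of no published proof of \eqref{E:EJ}.

A similar interchange of limits underlies the numerical determination of the critical points of $\Phi^4_2$ and $\Phi^4_3$, which are extrapolated from lattice models.
Pelissetto and Vicari \cite{PV} give the predicted expansions, and Okuda \cite{Oku} has recently analyzed the lattice corrections by nonrigorous effective field theory.

Let us mention the closest rigorous work.
Phase transitions were established for $\Phi^4_2$ in \cite{GJS75} and for $\Phi^4_3$ at $T=0$ in \cite{FSS,CGW}, in both cases for sufficiently large $\mu$.
Results valid up to the critical point include \cite{BD} in the symmetric phase and, on a fixed lattice, \cite{GPPS} in the broken phase.
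Thermal fields in $1+1$ dimensions were constructed in \cite{HK,GJ}.
For nonrelativistic Bose gases, classical field limits were obtained in \cite{LNR,FKSS,NZZ}, in a bounded or trapped geometry where no phase transition occurs.

\subsection{Problem settings and main results}
Consider a discrete torus of dimension two or three with mesh $a$, cell volume $v$, and nearest-neighbor Laplacian $\Delta_a$.
For $r\in\R$ and $h\geq0$, the lattice $\phi^4$ measure has density proportional to
\begin{align}\label{E:Model}
 \exp\Bigl\{-v\sum_x\Bigl(-\frac12\phi_x\Delta_a\phi_x+\frac14\phi_x^4+\frac r2\phi_x^2-h\phi_x\Bigr)\Bigr\}.
\end{align}
Its magnetization is the expectation of $\phi_x$.
By scaling, no generality is lost in setting the quartic coupling equal to one.
We use the usual counterterms
\begin{align}\label{E:Counter}
 r=-\mu-3W_a\quad\text{(dimension two)},\qquad
 r=-\mu-\frac{3W}{a}+\frac{3}{8\pi^2}\log\frac1a\quad\text{(dimension three)}.
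\end{align}
Here $W_a=(-\Delta+a^2)^{-1}(0,0)$ on $\Z^2$ and $W=(-\Delta)^{-1}(0,0)$ on $\Z^3$.
The counterterms do not depend on the torus, so in particular they do not depend on the temperature.

We define three continuum magnetizations by letting $a\to0$:
\begin{itemize}
\item $m_{T,\ell}(\mu,h)$ on $(\R/\ell\Z)^2\times(\R/T^{-1}\Z)$, where $\ell\in T^{-1}\N$ and $a=2^{-n}T^{-1}$;
\item $m^{(2)}_\ell(\mu,h)$ on $(\R/\ell\Z)^2$, where $\ell>0$ and $a=\ell/n$;
\item $m^{(3)}_\ell(\mu,h)$ on $(\R/\ell\Z)^3$, where $\ell\in\N$ and $a=2^{-n}$.
\end{itemize}
These limits exist by \cite{GRS} in dimension two and by \cite{Par} in dimension three.
The second fact is only a convenience, since our proofs apply to any limit point.
All the magnetizations are nondecreasing in $\mu$ and $h$ by the Griffiths inequalities.
The \emph{critical point} of a family $m_\ell(\mu,h)$ is
\[
 \inf\Bigl\{\mu\in\R \Bigm| \lim_{h\downarrow0}\limsup_{\ell\to\infty}m_\ell(\mu,h)>0\Bigr\}.
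\]
We write $\mu_c(T)$, $\mu_*$, and $\mu_{**}$ for the critical points of the three families above, in this order.
We use the following classical facts.
For $h>0$, the limit of $m^{(2)}_\ell(\mu,h)$ as $\ell\to\infty$ exists \cite{GRS,SG}.
The number $\mu_*$ is finite \cite{GJS74,GJS75}, and so is $\mu_{**}$ \cite{BFS,FSS}.

We begin with dimensional reduction for the equation of state.

\begin{theorem}\label{T:Red}
There are constants $c,T_0>0$ with the following property.
Let $T\geq T_0$, let $\ell\in T^{-1}\N$ satisfy $\ell\sqrt T\geq2$, and put $\delta_T=cT^{-1}\log^{16}T$.
Then
\begin{align}\label{E:Red}
 m^{(2)}_{\ell\sqrt T}(\mu-\delta_T,h)
 \leq\frac{1}{\sqrt T}\,m_{T,\ell}\Bigl(\frac{3}{4\pi}T\log T+\mu T,\;T^{3/2}h\Bigr)
 \leq m^{(2)}_{\ell\sqrt T}(\mu+\delta_T,h)
\end{align}
for all $|\mu|\leq\log T$ and $0\leq h\leq1$.
\end{theorem}

The whole error in \eqref{E:Red} is carried by the mass parameter.
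The inequalities therefore survive the limits $\ell\to\infty$ and $h\downarrow0$, and they determine the critical curve.

\begin{theorem}\label{T:Tc}
As $T\to\infty$,
\[
 \mu_c(T)=\frac{3}{4\pi}T\log T+\mu_*T+O(\log^{16}T).
\]
\end{theorem}

For large $\mu$, let $T_\mu$ solve $\mu=\frac3{4\pi}T\log T+\mu_*T$.
By Theorem \ref{T:Tc}, after enlarging $c$ and $T_0$, the symmetry is broken for $T_0\leq T\leq T_\mu-c\log^{15}\mu$ and is restored for every $T\geq T_\mu+c\log^{15}\mu$.
Thus \eqref{E:EJ} holds with
\[
 k=\frac{3}{2\pi}\,e^{4\pi\mu_*/3}.
\]
In terms of the usual critical coupling $f$ of $\Phi^4_2$, one has $\mu_*=\frac3{4\pi}\log f-1/f$.
The numerical value $f\approx11.0997$ of \cite{Oku} gives $k\approx3.6$.
The estimate $k=2.1(2)$ of \cite{BITU} was obtained at $T<10$, a range about which our theorem says nothing.

The same argument controls the lattice critical points.
Let $\mu_*(a)$ and $\mu_{**}(a)$ be the critical points of \eqref{E:Model}--\eqref{E:Counter} on square and cubic tori with a fixed mesh $a$.

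\begin{theorem}\label{T:Lat}
As $a\to0$, we have $\mu_*(a)=\mu_*+O(a^2\log^{15}(1/a))$.
Moreover, along $a=2^{-n}$, we have $\mu_{**}(a)=\mu_{**}+O(a^{1/31})$.
\end{theorem}

The first statement is the expansion predicted in \cite[Eq.~(3)]{PV}, except that the power of the logarithm there is $2$.
The exponents $15$, $16$, and $1/31$ have not been optimized.
Our results concern one-component fields, and they give no information on critical exponents.

\subsection{Idea of proof}
We pass from mesh $a$ to mesh $2a$ one direction at a time, by a continuous deformation.
The edges in the chosen direction receive alternately the conductances $1/(1-s)$ and $1/(1+s)$.
At $s=0$ this is the original lattice.
As $s\to1$, every other edge is contracted, and the mesh in this direction is doubled.
The model remains ferromagnetic and vertex-transitive throughout.
Repeated doubling turns the slab into a single layer of mesh $1/T$, which is a lattice approximation of $\Phi^4_2$.

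Let $m$ be the magnetization and let $\zeta$ be the Wick-ordered mass parameter in lattice units.
The main estimate is
\begin{align}\label{E:Idea}
 |\partial_sm-(\text{explicit term})\,\partial_\zeta m|\leq\delta\,\partial_\zeta m,
\end{align}
with $\delta$ small and independent of the volume.
Both derivatives may be very large near the transition, but only their ratio matters.
Comparing critical points through such ratios goes back to Aizenman and Grimmett \cite{AG}.
Here the ratio has to be computed to second order in the coupling, with errors that are summable over all scales.

The two derivatives in \eqref{E:Idea} are linear functionals of the kernel $D(x,y)=\partial_h\langle\phi_x\phi_y\rangle$.
We first use random currents to prove a differentiated form of the Gaussian inequality, which bounds the $h$-derivative of every even correlation in terms of $D$.
For four points, a sharper bound is contained in the work of Camia, Jiang, and Newman \cite{CJN}.
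We then combine correlation inequalities with the Schwinger--Dyson equations, as Brydges, Fr\"ohlich, and Sokal \cite{BFS} did in the massive regime.
This shows that $D$ is nonnegative and almost superharmonic on a mesoscopic scale, and a Liouville argument bounds it by its diagonal value $2\partial_\zeta m$.
Two further applications of the Schwinger--Dyson equations give \eqref{E:Idea}.
No decay of correlations is used.

\subsection{Organization of the paper}
Section \ref{S:Pre} introduces the deformed Laplacian and its resolvent.
Section \ref{S:Cor} contains the correlation inequality and the Schwinger--Dyson equations, and Section \ref{S:Est} derives a priori estimates from them.
We prove \eqref{E:Idea} in Section \ref{S:Con} and the three theorems in Section \ref{S:Main}.
Two lemmas on lattice Green functions are proved in Section \ref{S:Aux}.

\section{Preliminaries}\label{S:Pre}
The notations $A\lesssim B$ and $A=O(B)$ mean that $|A|\leq cB$ with an absolute constant $c$.

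\subsection{Basic notations}
Let $\Lambda=\prod_{i=1}^3\Z/n_i\Z$ with $n_i\geq1$.
We regard functions on $\Lambda$ as periodic functions on $\Z^3$, and we identify operators with their kernels.
The identity operator is $I$, and $\mathbf 1$ is the kernel with all entries equal to one.
A number added to an operator stands for a multiple of $I$.
We write $\tau(K)=|\Lambda|^{-1}\operatorname{tr}K$, and $E\circ F$ is the entrywise product of two kernels.

Let $U_if(x)=f(x+e_i)$.
The symbol $\nabla$ stands for any of the operators $U_i^{\pm1}-1$ acting on one variable, and norms of $\nabla F$ include the maximum over these choices.
Let $d(x,y)$ be the Euclidean distance on the torus.
Let $\rho(x,y)$ be one plus the distance between the projections of $x$ and $y$ to the first two coordinates.
We call $t\in(0,1]$ \emph{admissible} if $n_1,n_2\geq t^{-1/2}$.

Given an admissible $\kappa$, define the weight
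\[
 w(x_1,\dots,x_n)=\exp\bigl(\alpha\sqrt\kappa\,\max_{i,k}d(x_i,x_k)\bigr),
\]
where $\alpha>0$ is the absolute constant of Lemma \ref{L:H} below.
Let $|\cdot|_\infty$ be the maximum norm.
For a function $F$ on $\Lambda^n$ and kernels $K$ and $E$, we set
\[
 \|F\|=\Bigl|\frac Fw\Bigr|_\infty,\qquad
 \|K\|_1=\max_x\sum_y|K(x,y)|w(x,y),\qquad
 [E]=\|E\|+\Bigl\|\frac{\nabla E}{\rho^{-1}+\sqrt\kappa}\Bigr\|.
\]
The norm $[E]_0$ is defined like $[E]$, with $w$ replaced by $1$.
The norm $\|\cdot\|_1$ is submultiplicative, and $\|KF\|\leq\|K\|_1\|F\|$ when $K$ acts on one variable of $F$.
Also, $[E]\leq[E]_0$ and $[E\circ F]\lesssim[E]_0[F]$.

\subsection{Dimerized Laplacian}
Fix $j\in\{1,2,3\}$ with $n_j$ even, and numbers $\beta_i\in[1/4,1]$ for $i\neq j$.
Let $\epsilon(x)=(-1)^{x_j}$ and define the involutions
\[
 Sf(x)=f(x+\epsilon(x)e_j),\qquad Rf(x)=f(x-\epsilon(x)e_j).
\]
They satisfy $S+R=U_j+U_j^{-1}$, $S-R=\epsilon(U_j-U_j^{-1})$, and $SR+RS=U_j^2+U_j^{-2}$.
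For $s\in[0,1)$ and $t>0$, let
\[
 L=\frac{1-S}{1-s}+\frac{1-R}{1+s}+L_\perp,\qquad
 L_\perp=\sum_{i\neq j}\beta_i(2-U_i-U_i^{-1}),\qquad C_t=(L+t)^{-1}.
\]
The operator $L$ is the Laplacian of a weighted graph, so $tC_t$ is a symmetric Markov kernel.
The graph is vertex-transitive, because it is invariant under the translations by $2e_j$ and $e_i$, $i\neq j$, and under the reflection $x_j\mapsto1-x_j$.

Although $L$ is unbounded as $s\to1$, its resolvent is regular there.
Put
\begin{gather*}
 \theta=\frac{1-s^2}{4},\qquad z=L_\perp+t,\qquad P=\frac14(2-U_j^2-U_j^{-2}),\qquad H_t=(P+z+\theta z^2)^{-1},\\
 N=\frac{1+s}{4}(1+S)+\frac{1-s}{4}(1+R)=\frac14(2+U_j+U_j^{-1})+\frac s4(S-R).
\end{gather*}
Using $S^2=R^2=1$, we find $N=1-\theta(L-L_\perp)$ and $N(L-L_\perp)=P$.
Since $z$ and $P$ commute with $S$ and $R$, it follows that
\begin{align}\label{E:Res}
 (N+\theta z)(L+t)=P+z+\theta z^2,\qquad C_t=(N+\theta z)H_t.
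\end{align}
The first identity also holds for $t=0$, and the second defines $C_t$ at $s=1$.
Differentiation gives
\begin{align}\label{E:dC}
 \partial_sC_t=\frac14(S-R)H_t-\frac s2\bigl\{zH_t-(N+\theta z)(zH_t)^2\bigr\}.
\end{align}

\subsection{Estimates for resolvents}
Let $\partial$ denote $U_j^2-1$ or $U_i-1$ with $i\neq j$.
All estimates below are uniform in $s\in[0,1]$.

\begin{lemma}\label{L:H}
There is an absolute constant $\alpha>0$ such that, for $\kappa\leq t\leq1$,
\begin{gather}
 \|H_t\|_1\lesssim t^{-1},\qquad\|\partial H_t\|_1\lesssim t^{-1/2},\qquad\|zH_t\|_1+|H_t|_\infty\lesssim\log(2/t),\label{E:H1}\\
 \sum_{y_3}|\partial H_t(x,y)|w(x,y)\lesssim\frac{e^{-\alpha\sqrt t\rho(x,y)}}{\rho(x,y)},\qquad
 \tau(H_t^2)\lesssim\frac1{\sqrt t}+\frac1{tn_3}.\label{E:H2}
\end{gather}
If in addition $n_3\geq t^{-1/2}$, then $|H_t|\lesssim(1+d)^{-1}$.
\end{lemma}

The proof is in Section \ref{S:Aux}.
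We record the consequences for $C_t$.
Since
\[
 (U_j-1)(2+U_j+U_j^{-1})=(1+U_j^{-1})(U_j^2-1),
\]
the kernel $\nabla C_t$ is obtained from $\partial H_t$ and $tH_t$ by applying operators of bounded range with bounded coefficients.
Hence, for $\kappa\leq t\leq1$,
\begin{gather}
 \|C_t\|_1\lesssim t^{-1},\qquad\|\nabla C_t\|_1\lesssim t^{-1/2},\qquad|\nabla C_\kappa|\lesssim\rho^{-1}+\sqrt\kappa,\label{E:C1}\\
 \tau(C_t^2)\lesssim\frac1{\sqrt t}+\frac1{tn_3},\qquad\tau(C_t)\lesssim1+\frac{\log(2/t)}{n_3},\qquad
 C_t\lesssim\frac1{1+d}\quad\text{if }n_3\geq t^{-1/2}.\label{E:C2}
\end{gather}
The bound on $\tau(C_t)$ comes from integrating $\partial_t\tau(C_t)=-\tau(C_t^2)$.
Moreover,
\begin{align}\label{E:C3}
 \sum_{x'}\bigl(|\partial H_\kappa(x,x')|+|\nabla C_\kappa(x,x')|\bigr)\frac{w(x,x')}{\rho(x',y)}\lesssim\log(2/\kappa),\qquad x,y\in\Lambda.
\end{align}
Indeed, the contribution of $\kappa H_\kappa$ is bounded.
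By \eqref{E:H2}, the remaining part of the sum over $x_3'$ is $O(\rho^{-2}e^{-\alpha\sqrt\kappa\rho})$, where $\rho$ is the smaller of $\rho(x,x')$ and $\rho(x',y)$.
Summing over $(x'_1,x'_2)$ gives the logarithm.
Finally, the identity $F=C_t(L+t)F$ and \eqref{E:C1} yield
\begin{align}\label{E:Grad}
 \|\nabla F\|\lesssim t^{-1/2}\|LF\|+t^{1/2}\|F\|,\qquad\kappa\leq t\leq1,
\end{align}
where $\nabla$ and $L$ act on the same variable.
The same holds with $|\cdot|_\infty$ in place of $\|\cdot\|$.

\begin{lemma}\label{L:dC}
We have $\tau(\partial_sC_\kappa\,\mathbf 1)=0$.
For every kernel $E$ and every admissible $\kappa_0\leq\kappa$,
\[
 |\tau(\partial_sC_\kappa\,E)|\lesssim\log^2(2/\kappa)\,[E],\qquad
 |\partial_s\tau(C_\kappa-C_{\kappa_0})|\lesssim\kappa\log^3(2/\kappa_0).
\]
\end{lemma}

\begin{proof}
The first claim holds because $C_\kappa\mathbf 1=\kappa^{-1}\mathbf 1$ for all $s$.
By \eqref{E:H1}, the expression in braces in \eqref{E:dC} has $\|\cdot\|_1$-norm $O(\log^2(2/\kappa))$ at $t=\kappa$.
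The kernel $K=(S-R)H_\kappa$ satisfies $K(x+e_j,y+e_j)=-K(x,y)$, so
\[
 \tau(KE)=\frac{1}{2|\Lambda|}\sum_{x,y}K(x,y)\{E(y,x)-E(y+e_j,x+e_j)\}.
\]
This is $O(\log(2/\kappa)[E])$ by \eqref{E:H1} and \eqref{E:C3}, which proves the first estimate.

The operator $S-R$ changes the parity of $x_j$, while $H_t$ preserves it.
Thus $\tau((S-R)H_t)=0$ and
\[
 \partial_s\tau(C_t)=-\frac s2\,\tau\bigl(X-(N+\theta z)X^2\bigr),\qquad X=zH_t.
\]
We have $\partial_tX=H_t\{1-(1+2\theta z)X\}$ and $X^2=H_tzX$.
Therefore $\partial_t\partial_s\tau(C_t)$ has the form $\tau(H_tK')$, where the absolute row sums of $K'$ are $O(\log^2(2/t))$.
By \eqref{E:H1} with $\kappa$ replaced by $t$, it is $O(\log^3(2/t))$.
Integration over $[\kappa_0,\kappa]$ gives the second estimate.
\end{proof}

We also need the standard asymptotics of the Green function $C^\infty_t(y)=(-\Delta+t)^{-1}(0,y)$ of $\Z^3$.
Let $\mathcal Y_\omega(y)=e^{-\omega|y|}/(4\pi|y|)$.
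The next lemma is proved in Section \ref{S:Aux}.

\begin{lemma}\label{L:Green}
For $0<t\leq1/4$ and $y\neq0$,
\begin{gather*}
 C_t^\infty(y)\lesssim\frac{e^{-\alpha\sqrt t|y|}}{|y|},\qquad
 C_t^\infty(y)=\mathcal Y_{\sqrt t}(y)+O(|y|^{-2}),\qquad
 C_t^\infty(0)=W-\frac{\sqrt t}{4\pi}+O(t),\\
 \sum_{x\in\Z^3}\bigl\{C_t^\infty(x)^3-C_{4t}^\infty(x)^3\bigr\}=\frac{\log2}{16\pi^2}+O(t^{1/3}).
\end{gather*}
\end{lemma}

\section{Correlation inequalities and Schwinger--Dyson equations}\label{S:Cor}
For $g>0$, $\nu\in\R$, $h\geq0$, and $s\in[0,1)$, let $\langle\cdot\rangle$ be the expectation on $\R^\Lambda$ with density proportional to
\begin{align}\label{E:Unit}
 \exp\Bigl\{-\frac12(\varphi,L\varphi)-\sum_x\Bigl(\frac g4\varphi_x^4+\frac\nu2\varphi_x^2-h\varphi_x\Bigr)\Bigr\}.
\end{align}
A dot denotes the derivative in $h$.
We set
\[
 m=\langle\varphi_x\rangle,\qquad G(x,y)=\langle\varphi_x\varphi_y\rangle,\qquad D=\dot G.
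\]
By transitivity, $m$, $G_0=G(x,x)$, and $D_0=D(x,x)$ do not depend on $x$.
The Griffiths and Cauchy--Schwarz inequalities give $0\leq G\leq G_0$, $0\leq m\leq\sqrt{G_0}$, and $D\geq0$.

\subsection{A differentiated Gaussian inequality}
For even $n$, let $S_n=\langle\varphi_{x_1}\cdots\varphi_{x_n}\rangle$.
Let $\mathcal G_n$ be the sum, over all pairings of $x_1,\dots,x_n$, of the corresponding products of $G$.

\begin{lemma}\label{L:Gauss}
For even $n$, we have $0\leq S_n\leq\mathcal G_n$ and $0\leq\dot S_n\leq2^n\dot{\mathcal G}_n$.
\end{lemma}

\begin{proof}
Consider first an Ising model on a finite set with ferromagnetic pair couplings and no field.
Fix sites $x_1,\dots,x_n$, not necessarily distinct, and two sites $p\neq q$.
For $A\subset J=\{1,\dots,n\}$, put $\sigma_A=\prod_{i\in A}\sigma_{x_i}$.
Newman's inequality \cite{New} states that, for $B\subset J$ of odd size,
\begin{align}\label{E:Newman}
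 \langle\sigma_q\sigma_B\rangle\leq\sum_{k\in B}\langle\sigma_q\sigma_{x_k}\rangle\langle\sigma_{B\setminus k}\rangle.
\end{align}
With a semicolon denoting covariance, we claim that
\begin{align}\label{E:Ising}
 \langle\sigma_J;\sigma_p\sigma_q\rangle\leq\sum_{|A|\text{ odd}}\ \sum_{i\in A,\ k\in J\setminus A}
 \langle\sigma_{x_i}\sigma_{x_k};\sigma_p\sigma_q\rangle\,\langle\sigma_{A\setminus i}\rangle\,\langle\sigma_{(J\setminus A)\setminus k}\rangle.
\end{align}

We use the random current representation \cite{Aiz}.
Let $A,B\subset J$ be disjoint and of odd size.
Consider the pairs of currents in which the first has sources $p$, $q$, and $x_i$, $i\in A\cup B$, counted modulo two, and the second has no sources.
Let $\mathcal C(p)$ be the cluster of $p$ in the sum of the two currents.
Define $\Psi_p(A,B)$ as the total weight, divided by the square of the partition function, of those pairs for which $\mathcal C(p)$ contains every $x_i$ with $i\in A$, no $x_k$ with $k\in B$, and not $q$.
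Define $\Psi_q$ by exchanging $p$ and $q$.
Every cluster contains an even number of sources, so the switching lemma gives
\[
 \langle\sigma_J;\sigma_p\sigma_q\rangle=\sum_{|A|\text{ odd}}\Psi_p(A,J\setminus A),\qquad
 \Psi_q(\{k\},\{i\})\leq\langle\sigma_{x_i}\sigma_{x_k};\sigma_p\sigma_q\rangle.
\]
Fix the set $\mathcal C(p)$ and sum over the currents outside it.
The result depends on $B$ only through the correlation $\langle\sigma_q\sigma_B\rangle$ of the model on the complement of $\mathcal C(p)$, read as zero if one of its sites lies in $\mathcal C(p)$.
Apply \eqref{E:Newman} in this model, and use the Griffiths inequality to bound the factor $\langle\sigma_{B\setminus k}\rangle$ by its value in the full model.
This gives
\[
 \Psi_p(A,B)\leq\sum_{k\in B}\Psi_p(A,\{k\})\langle\sigma_{B\setminus k}\rangle.
\]
In each configuration counted by $\Psi_p(A,\{k\})$, parity forces $x_k\in\mathcal C(q)$.
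Hence
\[
 \Psi_p(A,\{k\})\leq\Psi_q(\{k\},A)\leq\sum_{i\in A}\Psi_q(\{k\},\{i\})\langle\sigma_{A\setminus i}\rangle,
\]
where the last step is the previous bound with $p$ and $q$ exchanged.
This proves \eqref{E:Ising}.

By the Simon--Griffiths construction \cite{SG}, the variables $\varphi_x$ are limits, with all joint moments, of normalized block sums of spins in ferromagnetic Ising models.
We represent the field $h$ by couplings to a ghost site $q$, which does not change even correlations.
Iterating \eqref{E:Newman} and summing over blocks gives $S_n\leq\mathcal G_n$.
Summing \eqref{E:Ising} over the blocks and over all sites $p\neq q$ gives
\[
 \dot S_n\leq\sum_{|A|\text{ odd}}\ \sum_{i\in A,\ k\notin A}D(x_i,x_k)\,\mathcal G_{n-2}\bigl((x_l)_{l\neq i,k}\bigr)\leq2^n\dot{\mathcal G}_n.
\]
The lower bounds are the Griffiths inequalities.
\end{proof}

\subsection{Schwinger--Dyson equations}
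Let $\mathcal W(f)=\log\langle\cosh(f,\varphi)\rangle$, and let $u_n(x_1,\dots,x_n)$ be its $n$-th derivative at $f=0$.
In particular, $u_2=G$.
Write $\mathcal W_x=\partial\mathcal W/\partial f_x$, and similarly for higher derivatives.
Integrating by parts in $\varphi_x$ against $\sinh(f,\varphi)$, we get
\[
 (L+\nu)\mathcal W_x+g(\mathcal W_{xxx}+3\mathcal W_x\mathcal W_{xx}+\mathcal W_x^3)
 =f_x+h\frac{\langle\sinh(f,\varphi)\rangle}{\langle\cosh(f,\varphi)\rangle}.
\]
Put $x=x_1$ and differentiate in $f_{x_2},\dots,f_{x_n}$ at $f=0$.
For even $n$, this gives
\begin{align}\label{E:SD}
 (L+\nu)u_n+gk_n=\delta_{n,2}I+b_n.
\end{align}
Here $L$ acts on $x_1$, the function $k_n$ comes from the expression multiplied by $g$, and $b_n$ does not depend on $x_1$.

The function $u_n$ is a linear combination of products of even moments, indexed by the partitions of $(x_1,\dots,x_n)$.
The same is true of $k_n$, with the list $(x_1,x_1,x_1,x_2,\dots,x_n)$.
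Lemma \ref{L:Gauss} therefore shows that, for $n\leq6$,
\begin{align}\label{E:Urs}
 |u_n|\lesssim\mathcal G_n,\qquad|\dot u_n|\lesssim\dot{\mathcal G}_n,\qquad
 |k_n|_\infty\lesssim G_0^{n/2+1},\qquad\|\dot k_n\|\lesssim G_0^{n/2}\|D\|.
\end{align}

We need two cases of \eqref{E:SD} in explicit form.
Define
\[
 V(x,y)=u_4(x,x,x,y),\quad Y(x,y)=u_4(x,x,y,y),\quad Z(x,y)=u_6(x,x,x,y,y,y),
\]
and let $A=\nu+3gG_0$ and $b=hm$.
Then
\begin{align}
 (L+A)G&=I-gV+b\mathbf 1,\label{E:SD2}\\
 V(L+A)&=-g(6\,G\circ G\circ G+9\,G\circ Y+Z)+b'\mathbf 1.\label{E:SD4}
\end{align}
The second equation is \eqref{E:SD} with $n=4$ at the point $(y,x,x,x)$.
The term $b'$ does not depend on $y$, and by transitivity it does not depend on $x$ either.

\section{Estimates for correlation functions}\label{S:Est}
In this section and the next, $g$ is smaller than an absolute constant and $\Theta=\log(1/g)$.
We fix an admissible $\kappa_0\in[g^2,2g]$, assume $0\leq h\leq8g$, and write
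\begin{align}\label{E:zeta}
 \nu=-3g\tau(C_{\kappa_0})-\zeta.
\end{align}
We work under one of the following conditions, which also fix $\kappa$ and a number $M$.
\begin{itemize}
\item[(I)] $|\zeta|\leq2g\Theta^2$. We set $\kappa=g\Theta^3$ and $M=\Theta^2$.
\item[(II)] $|\zeta|\leq2g^{3/2}$, $\max\{\kappa_0,h\}\leq g^{3/2}$, and $\min_in_i\geq g^{-3/4}$. We take any $\kappa\in[g^{31/30},5g^{31/30}]$ and set $M=1$.
\end{itemize}
Condition (I) allows any number of layers.
Condition (II) will be used when the mesh is much smaller than the thickness of the slab.

\subsection{Basic bounds}

\begin{lemma}\label{L:Basic}
Under \emph{(I)} or \emph{(II)}, we have $|\nu|\lesssim gM$, $G_0\lesssim M$, and $|LG-I|_\infty\lesssim gM^2$.
For $n=4,6$,
\[
 |u_n|_\infty\lesssim M^3,\qquad|Lu_n|_\infty\lesssim gM^4,\qquad
 \|\dot u_n\|\lesssim M^2\|D\|,\qquad\|L\dot u_n\|\lesssim gM^4\|D\|.
\]
\end{lemma}

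\begin{proof}
The bound on $\nu$ follows from \eqref{E:C2}.
If $\nu+gG_0<2g$, then $G_0\lesssim M$.
Otherwise, the Griffiths inequality $k_2(x,y)=\langle\varphi_x^3\varphi_y\rangle\geq G_0G(x,y)$ and \eqref{E:SD} give $(L+2g)G\leq I+b\mathbf 1$ entrywise.
Applying the nonnegative kernel $C_{2g}$, we get $G_0\leq\tau(C_{2g})+4\sqrt{G_0}$, and again $G_0\lesssim M$.

The bounds on $u_n$ and $\dot u_n$ now follow from \eqref{E:Urs}, and the bound on $LG-I$ follows from \eqref{E:SD}.
For $n=4,6$, we apply $\kappa C_\kappa$ to \eqref{E:SD} in the variable $x_1$.
Since $b_n$ does not depend on $x_1$,
\[
 b_n=\kappa(1-\kappa C_\kappa)u_n+\kappa C_\kappa(\nu u_n+gk_n).
\]
Differentiating in $h$ and using $\kappa\leq gM^2$, we get $\|\dot b_n\|\lesssim gM^4\|D\|$.
Averaging \eqref{E:SD} over $x_1$ gives $|b_n|_\infty\lesssim gM^4$.
Inserting these two bounds into \eqref{E:SD} and its $h$-derivative completes the proof.
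\end{proof}

\subsection{Improved bounds on thick lattices}
Put $\eta=g^{1/30}$.
Under (II), $\kappa$ is comparable to $g\eta$.

\begin{lemma}\label{L:Fine}
Under \emph{(II)}, we have
\begin{align}\label{E:FineG}
 |A|\lesssim g\eta^3,\qquad G\lesssim\rho^{-1}+\eta^3,\qquad[G-C_\kappa]_0\lesssim\eta.
\end{align}
Moreover, for $n=4,6$,
\begin{align}\label{E:FineU}
 |u_n|_\infty\lesssim\eta^3,\quad|\nabla u_n|_\infty\lesssim\eta\sqrt\kappa,\quad
 \|\dot u_n\|\lesssim\eta^3\|D\|,\quad\|\nabla\dot u_n\|\lesssim\eta\sqrt\kappa\,\|D\|.
\end{align}
\end{lemma}

\begin{proof}
Let $t=g^{4/5}$, so that $g/t=\eta^6$.
We use the averaging operator $\Pi=tC_t$, which satisfies $1-\Pi=C_tL$.
Put $\xi=\langle(\Pi\varphi)_x^2\rangle$.
Then $0\leq\Pi G\Pi\leq\xi\lesssim1$ entrywise.
Lemma \ref{L:Basic} gives
\[
 G-\Pi G=C_t+O(\eta^6),\qquad\Pi G-\Pi G\Pi=\Pi C_t+O(\eta^6).
\]
The entries of $\Pi C_t$ are at most $t\tau(C_t^2)\lesssim\sqrt t\leq\eta^6$.
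Hence
\begin{align}\label{E:Split}
 G=C_t+\Pi G\Pi+O(\eta^6).
\end{align}
Integrating the first bound of \eqref{E:C2} over $[\kappa_0,t]$, we find $\tau(C_{\kappa_0}-C_t)\lesssim\sqrt t+\Theta/n_3\lesssim\eta^6$.
Together with \eqref{E:zeta} and \eqref{E:Split}, this yields
\begin{align}\label{E:A}
 A=3g\xi+O(g\eta^6).
\end{align}

By Lemma \ref{L:Basic}, applying $\Pi$ to one variable of $u_4$ or $u_6$ changes it by $O(\eta^6)$.
Therefore
\[
 \tau(\Pi^2V)=(\Pi^{\otimes4}u_4)(x,x,x,x)+O(\eta^6)
 =\langle(\Pi\varphi)_x^4\rangle-3\xi^2+O(\eta^6)\geq-2\xi^2-O(\eta^6).
\]
Multiply \eqref{E:SD2} by $\Pi^2$ and apply $\tau$.
Since $\Pi^2L$ and $G$ are positive semidefinite, $\tau(\Pi^2LG)\geq0$.
Also, $\tau(\Pi^2)\lesssim t^{3/2}=g\eta^6$ and $b\lesssim g^{3/2}$.
We obtain $A\xi\leq2g\xi^2+O(g\eta^6)$.
Comparison with \eqref{E:A} shows that $\xi\lesssim\eta^3$.
The first two bounds of \eqref{E:FineG} now follow from \eqref{E:A}, \eqref{E:Split}, and \eqref{E:C2}.

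Next, apply $\Pi$ to every variable in the first two bounds of \eqref{E:Urs}.
For $n=4,6$, every term on the right contains a factor $\Pi G\Pi\leq\xi$.
Thus
\[
 |\Pi^{\otimes n}u_n|_\infty\lesssim\xi,\qquad\|\Pi^{\otimes n}\dot u_n\|\lesssim\xi\|\Pi D\Pi\|\lesssim\xi\|D\|.
\]
By Lemma \ref{L:Basic}, removing the operators $\Pi$ costs $O(\eta^6)$ and $O(\eta^6\|D\|)$, respectively.
This proves the bounds on $u_n$ and $\dot u_n$.
The gradient bounds follow from \eqref{E:Grad} with the parameter $g\eta^{-3}$, because $\sqrt{g\eta^3}\leq\eta\sqrt\kappa$.

Finally, \eqref{E:SD2} reads $G-C_\kappa=C_\kappa F$, where
\[
 F=(\kappa-A)G-gV+b\mathbf 1,\qquad|F(x,y)|\lesssim\kappa\{C_t(x,y)+\eta^2\}.
\]
The entries of $C_\kappa C_t$ are $O(\kappa^{-1/2})$ by the Cauchy--Schwarz inequality and \eqref{E:C2}.
Hence $|G-C_\kappa|\lesssim\eta^2$.
By \eqref{E:C1} and \eqref{E:C3}, the gradient of $G-C_\kappa$ in the first variable is $O(\kappa\Theta+\eta^2\sqrt\kappa)$.
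The kernel is symmetric, so the last bound of \eqref{E:FineG} follows.
\end{proof}

\subsection{A Harnack inequality}
The next lemma bounds $D$ by its diagonal value, however large that value may be.

\begin{lemma}\label{L:Har}
Under \emph{(I)} or \emph{(II)}, we have $\|D\|\lesssim D_0$ and $\|\nabla D\|\lesssim\sqrt\kappa\,D_0$.
\end{lemma}

\begin{proof}
Differentiating \eqref{E:SD2} in $h$, we get $LD=\dot b\mathbf 1+F$, where $\dot b=m+h\dot m\geq0$ and
\[
 F=-\nu D-g\dot k_2=-AD-3gD_0G-g\dot V.
\]
Under (I) we estimate the first expression by \eqref{E:Urs} and Lemma \ref{L:Basic}.
Under (II) we estimate the second by Lemma \ref{L:Fine}.
In both cases,
\begin{align}\label{E:F}
 |F|\lesssim\Bigl(\frac\kappa\Theta+\frac g\rho\Bigr)\|D\|\,w.
\end{align}
Since $\nabla C_\kappa$ annihilates constants, $\nabla D=\nabla C_\kappa(\kappa D+F)$ in the first variable.
By \eqref{E:C1}, \eqref{E:C3}, and the symmetry of $D$,
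\begin{align}\label{E:GradD}
 \|\nabla D\|\lesssim(\sqrt\kappa+g\Theta)\|D\|\lesssim\sqrt\kappa\,\|D\|.
\end{align}

It remains to show $\|D\|\lesssim D_0$.
If this fails, there is a sequence of models with $g\to0$, $\|D\|>0$, and $D_0/\|D\|\to0$.
Choose $x_*,y_*$ with $D(x_*,y_*)=\|D\|w(x_*,y_*)$, and put
\[
 f(x)=\frac{D(x_*+x,y_*)}{D(x_*,y_*)},\qquad x\in\Z^3.
\]
Then $f(0)=1$ and $0\leq f(x)\leq e^{\alpha\sqrt\kappa|x|}$.
By \eqref{E:GradD}, $|\nabla f(x)|\lesssim\sqrt\kappa\,e^{\alpha\sqrt\kappa|x|}$.
Along a subsequence, the functions $f(\cdot/\sqrt\kappa)$ therefore converge locally uniformly to a continuous function $f_\infty\geq0$ on $\R^3$ with $f_\infty(0)=1$.
We may assume that $j$ is fixed and that the numbers $\beta_i$ converge.
We keep the same notation for their limits and set $\beta_j=1$.

Apply $N+\theta L_\perp$ to the equation for $LD$.
This operator has bounded range and bounded coefficients, and it fixes constants.
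By \eqref{E:Res} with $t=0$ and \eqref{E:F},
\[
 \kappa^{-1}(P+L_\perp+\theta L_\perp^2)f(x)=\gamma+O\Bigl(\Bigl(\frac1\Theta+\frac{g}{\kappa\rho(x_*+x,y_*)}\Bigr)e^{\alpha\sqrt\kappa|x|}\Bigr)
\]
with a number $\gamma\geq0$.
Multiply by $\kappa^{3/2}\psi(\sqrt\kappa x)$, where $\psi\in C_c^\infty(\R^3)$, and sum over $x$.
Since $n_1,n_2\geq\kappa^{-1/2}$, the error term contributes at most $c_\psi(\Theta^{-1}+g/\sqrt\kappa)$, which tends to zero.
On the left, we move the constant-coefficient operator onto $\psi$ and pass to the limit.
It follows that $\gamma$ converges to some $\gamma_\infty\geq0$ and that
\[
 -\sum_{i=1}^3\beta_i\,\partial_{x_i}^2f_\infty=\gamma_\infty\quad\text{in }\R^3.
\]
After a linear change of variables, the operator is $-\Delta$.
If $\gamma_\infty>0$, then the means of $f_\infty$ over large spheres are negative, which is impossible.
So $f_\infty$ is a nonnegative harmonic function, and $f_\infty\equiv1$ by Liouville's theorem.

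Passing to a further subsequence, let $\sqrt\kappa\,d(x_*,y_*)\to d_\infty\in[0,\infty]$.
If $d_\infty=0$, we take the shortest representative of $y_*-x_*$ and find
\[
 D_0/\|D\|=w(x_*,y_*)f(y_*-x_*)\to1,
\]
a contradiction.
If $d_\infty>0$, let $d_1=\min\{d_\infty,1\}/2$.
Moving from $x_*$ towards $y_*$, we find points $x$ with $\sqrt\kappa|x|\leq1$ and $d(x_*+x,y_*)\leq d(x_*,y_*)-d_1/\sqrt\kappa$.
The choice of $(x_*,y_*)$ then gives $f(x)\leq e^{-\alpha d_1}$, which contradicts $f_\infty\equiv1$.
\end{proof}

\section{Contraction of one lattice direction}\label{S:Con}
We fix $g$, $h$, $\kappa_0$, and $\kappa$, and write $m_s(\zeta)$ for the magnetization of \eqref{E:Unit} with $\nu$ given by \eqref{E:zeta}.
Define
\begin{align}\label{E:Qdelta}
 (Q_s,\delta)=
 \begin{cases}
 \bigl(0,\ g^2\Theta^{15}\bigr)&\text{under (I)},\\
 \bigl(\sum_yC_\kappa(x,y)^3,\ g^{2+1/31}\bigr)&\text{under (II)}.
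 \end{cases}
\end{align}

\subsection{The differential inequality}

\begin{lemma}\label{L:Diff}
Under \emph{(I)} or \emph{(II)}, we have $|\partial_sm_s-6g^2(\partial_sQ_s)\,\partial_\zeta m_s|\leq\delta\,\partial_\zeta m_s$.
\end{lemma}

\begin{proof}
The magnetization is the $h$-derivative of the pressure.
Exchanging the order of differentiation, we get
\begin{align}\label{E:dm}
 \partial_\zeta m_s=\frac12D_0,\qquad
 \partial_sm_s=-\frac12\tau(\partial_sL\,D)+\frac32gD_0\,\partial_s\tau(C_{\kappa_0}).
\end{align}
Since $\partial_sL=-(L+\kappa)(\partial_sC_\kappa)(L+\kappa)$,
\begin{align}\label{E:Tr}
 -\tau(\partial_sL\,D)=\tau\bigl(\partial_sC_\kappa\,(L+\kappa)D(L+\kappa)\bigr).
\end{align}
Let $B=A-\kappa$, so that $|B|\lesssim\kappa$ and $\dot B=3gD_0$.
We write $\equiv$ for equality up to a multiple of $\mathbf 1$.
Equations \eqref{E:SD2} and \eqref{E:SD4}, their transposes, and their $h$-derivatives give
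\begin{align*}
 G(L+\kappa)&\equiv I-BG-gV^T,\\
 (L+\kappa)D&\equiv-BD-3gD_0G-g\dot V,\\
 D(L+\kappa)&\equiv-BD-3gD_0G-g\dot V^T,\\
 \dot V(L+\kappa)&\equiv-B\dot V-3gD_0V-g(18\,G\circ G\circ D+9\,D\circ Y+9\,G\circ\dot Y+\dot Z).
\end{align*}
Multiply the second relation by $L+\kappa$ on the right and insert the other three.
The result is
\begin{align}\label{E:Exp}
 (L+\kappa)D(L+\kappa)\equiv-3gD_0I+18g^2\,G\circ G\circ D+E,
\end{align}
where
\[
 E=B^2D+6gBD_0G+gB(\dot V+\dot V^T)+3g^2D_0(V+V^T)+g^2(9\,D\circ Y+9\,G\circ\dot Y+\dot Z).
\]
By Lemma \ref{L:dC}, multiples of $\mathbf 1$ do not contribute to \eqref{E:Tr}.
Combining that lemma with \eqref{E:dm}--\eqref{E:Exp}, we obtain
\begin{align}\label{E:dm2}
 2\partial_sm_s=18g^2\tau\bigl(\partial_sC_\kappa\,(G\circ G\circ D)\bigr)+O\bigl(\Theta^2[E]+g\kappa\Theta^3D_0\bigr).
\end{align}
Note that $[D]\lesssim D_0$ by Lemma \ref{L:Har}.

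Assume (I).
Writing $G=C_\kappa+C_\kappa(\kappa G+LG-I)$ and using \eqref{E:C1} and Lemma \ref{L:Basic}, we get $[G]_0\lesssim M$.
Lemmas \ref{L:Basic} and \ref{L:Har}, and \eqref{E:Grad} with $t=\kappa$, give
\[
 [V]_0+[Y]_0\lesssim M^4,\qquad[\dot V]+[\dot Y]+[\dot Z]\lesssim M^4D_0.
\]
Since $|B|\lesssim gM^2$, we have $[E]+g^2[G\circ G\circ D]\lesssim g^2M^6D_0$.
Thus $|\partial_sm_s|\lesssim g^2\Theta^{14}D_0$, which proves the claim for small $g$.

Assume (II).
Now $[C_\kappa]_0\lesssim1$ by \eqref{E:C1} and \eqref{E:C2}.
Lemmas \ref{L:Fine} and \ref{L:Har} give
\[
 [G]_0\lesssim1,\qquad[V]_0+[Y]_0\lesssim\eta,\qquad[\dot V]+[\dot Y]+[\dot Z]\lesssim\eta D_0.
\]
Since $|B|\lesssim g\eta$, we have $[E]\lesssim g^2\eta D_0$.
The gradient bound of Lemma \ref{L:Har} shows that $|D-D_0\mathbf 1|\lesssim\sqrt\kappa\,d\,wD_0$.
Together with $C_\kappa\lesssim(1+d)^{-1}$ and \eqref{E:C1}, this yields
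\[
 [C_\kappa\circ C_\kappa\circ(D-D_0\mathbf 1)]\lesssim\sqrt\kappa\,D_0.
\]
By \eqref{E:FineG}, it follows that $[G\circ G\circ D-D_0\,C_\kappa\circ C_\kappa]\lesssim\eta D_0$.
Since $3\tau(\partial_sC_\kappa\,(C_\kappa\circ C_\kappa))=\partial_sQ_s$, formula \eqref{E:dm2} becomes
\[
 2\partial_sm_s=6g^2D_0\,\partial_sQ_s+O(g^2\eta\Theta^3D_0).
\]
This proves the claim, because $\eta\Theta^3=o(g^{1/31})$.
\end{proof}

\subsection{Comparison of the endpoints}
As $s\to1$, the term $(\varphi,(1-S)\varphi)/(1-s)$ forces $S\varphi=\varphi$.
More precisely, rescale $(1-S)\varphi$ by $\sqrt{1-s}$ and use dominated convergence.
This shows that $m_s(\zeta)$ extends continuously to $s=1$, jointly in $(s,\zeta)$.
The limit $m_1$ is the magnetization of the model on the subspace $\{S\varphi=\varphi\}$ whose density is given by the remaining terms of \eqref{E:Unit}.

\begin{lemma}\label{L:Step}
Assume \emph{(I)} or \emph{(II)}, with the bound on $|\zeta|$ halved.
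Then $m_0(\zeta)=m_1(\zeta')$ for some $\zeta'$ with $|\zeta'-\zeta-6g^2(Q_0-Q_1)|\leq\delta$.
\end{lemma}

\begin{proof}
Let $\zeta_\pm(s)=\zeta+6g^2(Q_0-Q_s)\pm s\delta$.
Under (II), we have $Q_s\lesssim\Theta$.
Indeed, by \eqref{E:C1} and \eqref{E:C2}, the points with $d\leq\kappa^{-1/2}$ contribute $O(\Theta)$ and the others contribute $O(\kappa\|C_\kappa\|_1)$.
So in both cases the paths $\zeta_\pm$ stay in the range allowed by (I) or (II).
By Lemma \ref{L:Diff}, $m_s(\zeta_+(s))$ is nondecreasing and $m_s(\zeta_-(s))$ is nonincreasing in $s$.
Hence
\[
 m_1(\zeta_-(1))\leq m_0(\zeta)\leq m_1(\zeta_+(1)),
\]
and the claim follows from the continuity of $m_1$.
\end{proof}

\section{Dimensional reduction}\label{S:Main}

\subsection{Doubling the mesh}
We return to \eqref{E:Model}.
Fix a torus, a field $h$, and a reference mass $\omega>0$.
Let $\Gamma_a$ be the diagonal value of the kernel of $(-\Delta_a+\omega^2)^{-1}$ on the torus, taken with respect to the measure $v\sum_x$.
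Let $\mm_a(q)$ be the magnetization for $r=-3\Gamma_a-q$.
An identity such as $\mm_a(q)=\mm_{2a}(q+O(\delta))$ means that equality holds for some value of the $O$-term.

\begin{lemma}\label{L:Double}
Let $a$ be small, and let the sides of the torus be multiples of $2a$.
\begin{enumerate}
\item[(i)] In dimension two, suppose that both sides equal $\ell\geq2$, and that $\omega=1$, $h\leq1$, and $|q|\leq\log^2(1/a)$.
Then
\[
 \mm_a(q)=\mm_{2a}\bigl(q+O(a^2\log^{15}(1/a))\bigr).
\]
\item[(ii)] In dimension three, suppose that the sides are $\ell,\ell,\ell_3$, and that $1\leq\omega^2\leq1/(2a)$, $\omega\ell\geq2$, $h\leq\omega^3$, and $|q|\leq a^{-1}\log^{3/2}(1/a)$.
Then
\[
 \mm_a(q)=\mm_{2a}\bigl(q+O(\log^{15}(1/a))\bigr).
\]
\item[(iii)] In the setting of \emph{(ii)}, suppose also that $\omega^2\leq a^{-1/5}$, $\min\{\ell,\ell_3\}\geq a^{1/5}$, and $|q|\leq a^{-1/4}$.
Then
\[
 \mm_a(q)=\mm_{2a}\Bigl(q+\frac{3\log2}{8\pi^2}+O(a^{1/31})\Bigr).
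\]
\end{enumerate}
\end{lemma}

\begin{proof}
We double the directions one after another.
At each stage the lattice has meshes $a_i\in\{a,2a\}$ with $a_j=a$, and we extend \eqref{E:Model} and the definitions above to it with $v=\prod_ia_i$.
The substitution $\phi=av^{-1/2}\varphi$ turns this model into \eqref{E:Unit} and \eqref{E:zeta} at $s=0$, with
\[
 g=\frac{a^4}{v},\qquad\beta_i=\frac{a^2}{a_i^2},\qquad\kappa_0=a^2\omega^2,\qquad\zeta=a^2q,
\]
and with field $av^{1/2}h$.
In dimension two we take $n_3=1$.

At $s=1$, the sites are merged in pairs and the remaining edges in direction $j$ have conductance $1/2$.
Undoing the substitution gives exactly the model with $a_j=2a$ and cell volume $2v$.
By \eqref{E:Res}, the kernel $a^2v^{-1}C_t$ at $s=0$ and at $s=1$ is the Green function with squared mass $t/a^2$ of the lattice before and after the doubling, respectively.
So \eqref{E:zeta} matches the definition of $q$ at both ends.

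In case (i), we have $g\in\{a^2,a^2/2\}$, $\kappa_0=a^2$, and $n_1,n_2\geq1/a$, and the field is at most $\sqrt2a^2$.
In case (ii), we have $g\in\{a,a/2,a/4\}$, $a^2\leq\kappa_0\leq a/2$, and $n_1,n_2\geq1/(a\omega)$, and the field is at most $a$.
In both cases $|\zeta|\leq g\Theta^2$ at every stage.
Lemma \ref{L:Step} under (I) gives the claims.

In case (iii), we have $n_i\geq a^{-4/5}/2$, $\kappa_0\leq a^{9/5}$, and $|\zeta|\lesssim a^{7/4}$, and the field is at most $2a^{11/5}$.
We may therefore use (II), with the same value $\kappa=a^{31/30}$ at all three stages.
The number $a^{-2}g^2Q_s$ is the integral of the cube of the kernel $a^2v^{-1}C_\kappa$, so the three shifts of $q$ telescope.
Their sum is six times the difference of these integrals on the cubic lattices of meshes $a$ and $2a$.
Since $\sqrt\kappa\,n_i\geq a^{-1/4}$, the exponential bound of Lemma \ref{L:Green} allows us to replace the tori by infinite lattices with an error $O(a)$.
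The total shift is thus
\[
 6\sum_x\bigl\{C_\kappa^\infty(x)^3-C_{4\kappa}^\infty(x)^3\bigr\}+O(a^{1/31})=\frac{3\log2}{8\pi^2}+O(a^{1/31}).\qedhere
\]
\end{proof}

\subsection{Lattice critical points}
Let $\mm^{(2)}_a$ denote $\mm_a$ in dimension two with $\omega=1$ and side $\ell\geq2$.
Put
\[
 \mathcal I(\ell)=\frac1{2\pi}\sum_{n\in\Z^2\setminus\{0\}}K_0(\ell|n|),
\]
where $K_0$ is the modified Bessel function.
The function $\mathcal I$ is bounded on $[2,\infty)$ and tends to zero at infinity.
The Green function of $\Z^2$ is the sum of $C_t^\infty$ over the third coordinate.
Hence the method of images, Lemma \ref{L:Green}, and dominated convergence give $\Gamma_a-W_a\to\mathcal I(\ell)$ as $a\to0$.
By \eqref{E:Counter}, the parameter $\mu$ corresponds to $q=\mu-3(\Gamma_a-W_a)$.

Let $a_0$ be small and $\ell\in a_0\N$.
We apply Lemma \ref{L:Double} (i) repeatedly, from mesh $2^{-n}a_0$ up to mesh $a_0$, sum the errors, and let $n\to\infty$.
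This gives
\begin{align}\label{E:Two}
 m^{(2)}_\ell(\mu,h)=\mm^{(2)}_{a_0}\bigl(\mu-3\mathcal I(\ell)+O(a_0^2\log^{15}(1/a_0))\bigr),\qquad|\mu|\leq4\log\frac1{a_0},\quad h\leq1.
\end{align}

\begin{proof}[Proof of Theorem \ref{T:Lat}]
As $\ell\to\infty$ with $a_0$ fixed, both $\mathcal I(\ell)$ and $\Gamma_{a_0}-W_{a_0}$ tend to zero.
By \eqref{E:Two}, for large $\ell$ the number $m^{(2)}_\ell(\mu,h)$ lies between the magnetizations of the lattice model of mesh $a_0$ at the parameters $\mu\pm ca_0^2\log^{15}(1/a_0)$.
We let $\ell\to\infty$ and then $h\downarrow0$.
Taking $\mu$ slightly above and slightly below $\mu_*$ proves the first statement.

In dimension three, take $\omega=1$ and $\ell_3=\ell\in\N$.
By \eqref{E:Counter}, the parameter $\mu$ corresponds to
\begin{align}\label{E:q3}
 q=\mu-3\Bigl(\Gamma_a-\frac Wa\Bigr)-\frac{3}{8\pi^2}\log\frac1a.
\end{align}
Lemma \ref{L:Green} gives $\Gamma_a-W/a=-1/(4\pi)+O(a)+o(1)$, where $o(1)$ tends to zero as $\ell\to\infty$, uniformly in $a$.
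The shift in Lemma \ref{L:Double} (iii) is exactly the change of the last term of \eqref{E:q3} under $a\mapsto2a$.
So, for bounded $\mu$, $h\leq1$, small dyadic $a_0$, and large $\ell$, the number $m^{(3)}_\ell(\mu,h)$ lies between the lattice magnetizations of mesh $a_0$ at $\mu\pm ca_0^{1/31}$.
We conclude as before.
\end{proof}

\subsection{The thin slab}

\begin{proof}[Proof of Theorem \ref{T:Red}]
We take $\omega=\sqrt T$, $\ell_3=1/T$, and the field $T^{3/2}h$.
Put $\ell'=\ell\sqrt T$.

\textbf{Step 1:} we compute the thermal mass.
By the method of images and Lemma \ref{L:Green},
\[
 \lim_{a\to0}\Bigl(\Gamma_a-\frac Wa\Bigr)=-\frac\omega{4\pi}+\sum_{(n,k)\in(\Z^2\times\Z)\setminus\{0\}}\mathcal Y_\omega(\ell n,k/T).
\]
The first term and the terms with $n=0$ add up to
\[
 -\frac T{2\pi}\log\Bigl(2\sinh\frac{\omega}{2T}\Bigr)=\frac T{4\pi}\log T+O(1).
\]
For $n\neq0$, Poisson summation gives
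\[
 \sum_{k\in\Z}\mathcal Y_\omega(\ell n,k/T)=\frac T{2\pi}\sum_{p\in2\pi T\Z}K_0\bigl(\ell|n|\sqrt{\omega^2+p^2}\bigr).
\]
After summation over $n$, the terms with $p=0$ give $T\mathcal I(\ell')$.
The other terms give $O(Te^{-\sqrt T})$, because $\ell T\geq2\sqrt T$.
By \eqref{E:q3}, for all sufficiently small $a$, the mass parameter $\frac3{4\pi}T\log T+\mu T$ therefore corresponds to
\begin{align}\label{E:qa}
 q_a=T\{\mu-3\mathcal I(\ell')\}-\frac3{8\pi^2}\log\frac1a+O(1).
\end{align}

\textbf{Step 2:} we contract the slab to one layer.
As long as the mesh is at most $T^{-5}$, we use Lemma \ref{L:Double} (iii).
Its errors are summable, so the parameter keeps the form \eqref{E:qa} with $a$ the current mesh.
In particular, it satisfies $|q|\leq a^{-1/4}$ when $T$ is large.
We then apply Lemma \ref{L:Double} (ii) until the mesh equals $1/T$.
This takes $O(\log T)$ steps, each with an error $O(\log^{15}T)$.
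During these steps $|q|\lesssim T\log T$ and $1/a\geq2T$, so the hypotheses of (ii) hold.
We arrive at
\[
 \mm_a(q_a)=\mm_{1/T}\bigl(T\{\mu-3\mathcal I(\ell')\}+O(\log^{16}T)\bigr).
\]

\textbf{Step 3:} we identify the last model.
The lattice of mesh $1/T$ has a single layer.
Multiply lengths by $\sqrt T$ and divide $\phi$ by $\sqrt T$.
This gives the two-dimensional model with mesh $a_0=T^{-1/2}$, side $\ell'$, reference mass $1$, field $h$, and parameter $q/T$.
Letting $a\to0$, we obtain
\[
 \frac1{\sqrt T}\,m_{T,\ell}\Bigl(\frac3{4\pi}T\log T+\mu T,\;T^{3/2}h\Bigr)
 =\mm^{(2)}_{a_0}\bigl(\mu-3\mathcal I(\ell')+O(T^{-1}\log^{16}T)\bigr).
\]
We compare this with \eqref{E:Two} for the side $\ell'$ and the parameters $\mu\pm\delta_T$.
Since $\mm^{(2)}_{a_0}$ is nondecreasing, \eqref{E:Red} follows when the constant in $\delta_T$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Tc}]
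For large $T$, we may take $\mu=\mu_*\pm2\delta_T$ in \eqref{E:Red}.
We let $\ell\to\infty$ and then $h\downarrow0$.
With the plus sign, the lower bound has a positive limit.
With the minus sign, the upper bound tends to zero.
Since $m_{T,\ell}$ is nondecreasing in the mass parameter,
\[
 \Bigl|\mu_c(T)-\frac3{4\pi}T\log T-\mu_*T\Bigr|\leq2T\delta_T.\qedhere
\]
\end{proof}

\section{Proofs of auxiliary lemmas}\label{S:Aux}

\begin{proof}[Proof of Lemma \ref{L:H}]
On $\Z^3$, the operator $H_t$ is convolution with a function $H_t^\infty$ supported on the sublattice where $y_j$ is even.
After identifying this sublattice with $\Z^3$, its symbol is $1/\chi(k)$, where
\[
 \chi(k)=\frac{1-\cos k_j}{2}+\hat z+\theta\hat z^2,\qquad\hat z=t+\sum_{i\neq j}\beta_i(2-2\cos k_i),\qquad k\in[-\pi,\pi]^3.
\]
We have $\chi(k)\gtrsim|k|^2+t$ and $|\chi(k+i\vartheta)-\chi(k)|\lesssim|\vartheta|(|k|+|\vartheta|)$ for $|\vartheta|\leq1$.
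So the contour of Fourier inversion can be shifted by any $i\vartheta$ with $|\vartheta|\leq c_0\sqrt t$, where $c_0>0$ is a small absolute constant.
Let $p\in\{0,1,2\}$.
On the shifted contour, the derivatives of order $l\leq4$ of the symbol of $\partial^pH_t$ are $O((|k|+\sqrt t)^{p-2-l})$.
Use a smooth dyadic partition in $k$ and integrate by parts.
Apart from the exponential factor produced by the shift, the piece where $|k|$ is comparable to $2^{-n}$ contributes $O(2^{-n(1+p)}(1+2^{-n}|y|)^{-4})$.
Summing over $n\geq0$, we find an absolute constant $\alpha>0$ such that
\begin{align}\label{E:Hinf}
 |\partial^pH_t^\infty(y)|\lesssim(1+|y|)^{-1-p}e^{-3\alpha\sqrt t|y|},\qquad p=0,1,2.
\end{align}

The kernel on $\Lambda$ is the periodization of $H_t^\infty$, and $w(0,y)\leq e^{\alpha\sqrt t|y|}$ for every lift $y$.
The bounds on $\|\cdot\|_1$ follow by summing \eqref{E:Hinf} over $\Z^3$.
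For the pointwise bounds, write $y=(y',y_3)$ and note that
\[
 \sum_{y_3\in\Z}\frac1{(1+|y|)^2}\lesssim\frac1{1+|y'|},\qquad
 \sum_{y_3\in\Z}\frac{e^{-\alpha\sqrt t|y|}}{1+|y|}\lesssim\log\frac2t.
\]
Since $t$ is admissible, the sum of $e^{-\alpha\sqrt t|y'|}$ over the lifts $y'$ of a given point is bounded.
Each lift satisfies $1+|y'|\geq\rho$.
This proves the first bound of \eqref{E:H2} and the bound on $|H_t|_\infty$.
If $n_3\geq t^{-1/2}$, the same argument with lifts in all three directions gives $|H_t|\lesssim(1+d)^{-1}$.

Finally, $\tau(H_t^2)$ is the average of $\chi^{-2}$ over the discrete dual torus of the sublattice.
By admissibility, the average over $(k_1,k_2)$ is $O((k_3^2+t)^{-1})$.
Averaging over $k_3$ gives $O(t^{-1/2}+(tn_3)^{-1})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Green}]
The first bound follows from \eqref{E:Res} and \eqref{E:Hinf} with $s=0$ and $\beta_i=1$.
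Let $p_u$ and $\bar p_u$ be the heat kernels of $\Z^3$ and $\R^3$.
Their Laplace transforms in $u$ are $C_t^\infty$ and $\mathcal Y_{\sqrt t}$.
Fourier inversion gives $|p_u-\bar p_u|\lesssim u^{-5/2}$ for $u\geq1$.
For $y\neq0$ and $u\leq|y|^{4/3}$, both kernels are $O(e^{-c|y|^{2/3}})$; for $p_u$ this is the exponential Chebyshev inequality.
Integration in $u$ gives the second estimate.

Integrating against $ue^{-tu}$ instead, we get
\[
 -\partial_tC_t^\infty(y)=\frac{e^{-\sqrt t|y|}}{8\pi\sqrt t}+O(1),\qquad y\in\Z^3.
\]
At $y=0$, this yields the third estimate.
Combining it with the first two estimates and comparing the sum with an integral, we obtain
\begin{align*}
 -\partial_t\sum_yC_t^\infty(y)^3
 &=3\int_{\R^3}\mathcal Y_{\sqrt t}(y)^2\,\frac{e^{-\sqrt t|y|}}{8\pi\sqrt t}\,dy+O\Bigl(\frac{\log(2/t)}{\sqrt t}\Bigr)\\
 &=\frac1{32\pi^2t}+O\Bigl(\frac{\log(2/t)}{\sqrt t}\Bigr)
\end{align*}
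for $t\leq1$.
Integration over $[t,4t]$ proves the last estimate.
\end{proof}

\end{document}
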